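# Interpolation along leaves and the transcendence of K3 periods

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a K3 surface or an abelian surface over $\overline{\mathbb Q}$. We prove that every period $\frac1{2\pi i}\int_\gamma\omega$ of $H^2(X)$ is transcendental, unless $\omega$ or $\gamma$ is a combination of classes of algebraic curves. In particular $\omega^2/\pi$ is transcendental for every nonzero period $\omega$ of an elliptic curve over $\overline{\mathbb Q}$. This proves Lang's conjecture that $j'(\tau)$ is zero or transcendental whenever $j(\tau)$ is algebraic. We also obtain a modular Gelfond–Schneider theorem for totally real matrices. The proof applies a new interpolation estimate for integrable connections on an orthogonal Shimura variety of very large dimension.

## 1. Introduction

Fischler and Nakamaye [FN1, FN2] study interpolation on commutative algebraic groups. They ask for estimates along analytic subgroups, and they hope that their results will lead to new transcendence proofs. We prove an interpolation estimate along the leaves of an arbitrary integrable connection. We use it to treat periods of weight two, which are not covered by the theory of commutative groups. Throughout, $\overline{\mathbb Q}\subset\mathbb C$.

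### 1.1. Previous results

Wüstholz's analytic subgroup theorem [Wu] determines all $\overline{\mathbb Q}$-linear relations between periods of 1-forms; see [HW]. Much less is known for 2-forms.

* Lang [La] conjectured that if $j(\tau)$ is algebraic and $j'(\tau)\ne0$, then $j'(\tau)$ is transcendental. This is equivalent to the transcendence of $\omega^2/\pi$ for elliptic periods $\omega$. The case of complex multiplication (CM) follows from Chudnovsky's algebraic independence theorem [Ch]; see [Wa]. To my knowledge the non-CM case was open.
* For K3 surfaces, the results of Tretkoff [Tr], Bost–Charles [BC] and Kreutz–Shen–Vial [KSV] rest on Wüstholz's theorem. In particular, if $\omega$ is not a combination of divisor classes, then $\frac1{2\pi i}\int_\gamma\omega$ is transcendental for *at least one* cycle $\gamma$.
* G-function methods [An1, BBU] exclude relations of bounded degree for suitably chosen members of certain families. They do not apply to an arbitrary given member.

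### 1.2. New results

**Theorem 1.** *Let $X$ be a K3 surface or an abelian surface over $\overline{\mathbb Q}$. Suppose that $\omega\in H^2_{dR}(X/\overline{\mathbb Q})$ is not a $\overline{\mathbb Q}$-linear combination of divisor classes, and that $\gamma\in H_2(X(\mathbb C),\mathbb Q)$ is not a linear combination of classes of algebraic curves. Then $\frac1{2\pi i}\int_\gamma\omega$ is transcendental.*

In both excluded cases the number is algebraic, so the hypotheses are necessary.

**Corollary 2.** *Let $E,E'$ be elliptic curves in Weierstrass form over $\overline{\mathbb Q}$. Let $\omega,\eta$ be the integrals of $dx/y$ and $x\,dx/y$ over a nonzero class in $H_1(E,\mathbb Z)$, and define $\omega',\eta'$ likewise for $E'$.*

1. *The number $\omega\omega'/\pi$ is transcendental.*
2. *If $E$ and $E'$ are not isogenous, then $\pi,\omega\omega',\omega\eta',\eta\omega',\eta\eta'$ are linearly independent over $\overline{\mathbb Q}$.*
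3. *If $E$ has no CM, then $\pi,\omega^2,\omega\eta,\eta^2$ are linearly independent over $\overline{\mathbb Q}$.*

**Corollary 3 (Lang's conjecture).** *If $j(\tau)$ is algebraic and $j'(\tau)\neq0$, then $j'(\tau)$ is transcendental.*

**Theorem 4.** *Let $F\subset\mathbb R$ be a totally real number field, let $g\in\mathrm{GL}_2^+(F)$, and let $\tau$ be a non-quadratic point of the upper half plane. If $j(\tau)$ and $j(g\tau)$ are both algebraic, then $g$ is a scalar multiple of a rational matrix.*

For example, $j(\tau)$ and $j(\tau+\sqrt2)$ are never both algebraic.

All these statements follow from one theorem about motives for absolute Hodge cycles [DMOS]. Call a motive *abelian* if, over $\mathbb C$, it lies in the Tannakian category generated by abelian varieties. Examples are $h^2$ of abelian and K3 surfaces [DMOS, II.6.26], as well as $h^2$ of hyperkähler varieties with $b_2>3$ and $h^4$ of cubic fourfolds [An2]. We use Deligne's theorem in the following form [DMOS, I.2.9, I.2.11, II.6.25].

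**(D)** *A morphism of Hodge structures between abelian motives over $\mathbb C$ is absolute Hodge. That is, for $\sigma\in\mathrm{Aut}(\mathbb C)$, the conjugates of its de Rham and étale realizations come from a single morphism of Hodge structures between the conjugate motives. If the motives are defined over $\overline{\mathbb Q}$, so is the morphism.*

Let $F$ be a totally real number field. An *$F$-motive of K3 type* is an abelian motive $M$ over $\overline{\mathbb Q}$, with an action of $F$, whose Betti realization $V$ satisfies three conditions.

* Its Hodge types are among $(1,-1),(0,0),(-1,1)$.
* For each $\rho:F\to\mathbb R$, the space $V_\rho=V\otimes_{F,\rho}\mathbb R$ has $h^{1,-1}\le1$.
* It is polarized by an $F$-quadratic form $q$. Our sign convention is that $q$ is positive on the $(0,0)$-part of each $V_\rho$ and negative on its complement.

The de Rham realization $M_{dR}$ is a $\overline{\mathbb Q}$-structure on $V_{\mathbb C}=V\otimes_{\mathbb Q}\mathbb C$.

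**Theorem 5 (main theorem).** *Let $M$ be an $F$-motive of K3 type, and let $B\subset M_{dR}$ be a $\overline{\mathbb Q}$-subspace. Then the smallest $F$-subspace $U\subset V$ with $B\subset U_{\mathbb C}$ is a sub-Hodge structure.*

Grothendieck's period conjecture predicts this statement. For $H^1$ of an abelian variety, the same statement follows from the analytic subgroup theorem. Motives of K3 type are not closed under direct sums, so Theorem 5 does not decide arbitrary relations $\sum_i\int_{\gamma_i}\omega_i=0$.

### 1.3. The method

We embed $V$ isometrically in a quadratic space of huge dimension, in many ways, with denominator $m$. Each embedding $\iota$ gives an algebraic point of height $O(\log m)$ on a fixed Shimura variety, together with algebraic vectors $\iota(b)$, $b\in B$, in a flat bundle. The leaf through these vectors depends only on $\iota|_U$. If $U\ne V$, the embeddings outnumber their restrictions by a power of $m$, so the leaves carry many algebraic points. Sections 2 and 3 show that they can carry, on average, only a power of $\log m$.

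The use of Seshadri constants for interpolation comes from [FN2]. Two devices are modelled on OpenAI's work on the irrationality exponent of $\pi$ [OAI]: proving a weighted curve inequality and then applying Serre vanishing, and using transversal jets to truncate the leaves. We also use Shidlovsky's Wronskian argument, Laurent's interpolation determinants, and the standard denominator estimates for G-functions [An1].

## 2. Interpolation along leaves

In this section the ground field is $\mathbb C$. Let $S\subset\mathbb A^\mu$ be a smooth irreducible closed subvariety of dimension $d\ge1$, such that $(x_1,\dots,x_d):S\to\mathbb A^d$ is étale. Consider an integrable system
$$\partial v/\partial x_i=G_iv,\qquad G_i\in M_r(\mathcal O(S)),\quad 1\le i\le d. \tag{1}$$

Put $Y=S\times\mathbb A^r$. For $y=(x,v_0)\in Y$, let $v_y$ be the germ of solution at $x$ with value $v_0$. For $P\in\mathcal O(Y)$, let $P_y$ be the germ $P(\cdot,v_y(\cdot))$. The *bidegree* of a polynomial is the pair formed by its degree in $x_1,\dots,x_\mu$ and its degree in $v$.

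Call $y$ *free* if the following holds. For every irreducible subvariety $Z\subset S$ of positive dimension through $x$, and every analytic branch of $Z$ at $x$, some coordinate of $v_y$ restricted to that branch is transcendental over $\mathbb C(Z)$.

Let $J_{y,T}\subset \mathcal O(Y)$ be the ideal of those $P$ for which $P_y$ vanishes to order at least $T$ at $x$. Let $t=(t_1,\dots,t_d)$ be the coordinates $x_1,\dots,x_d$ recentred at $x$, and put $u=v-v_y(t)$. Then locally
$$J_{y,T}=(t)^T+(u).$$

**Theorem 6.** *Let $\Sigma\subset Y$ be a set of $E\geq1$ free points, and put $k=E(8E)^\mu$. For all sufficiently large $T$, and all $n$ sufficiently large in terms of $T$, the polynomials of bidegree at most $(2nT,2nk)$ map onto*
$$\bigoplus_{y\in\Sigma}\mathcal O(Y)/J_{y,T}^n .$$

The thresholds for $T$ and $n$ may depend on $\Sigma$. What matters is that $k$ is polynomial in $E$.

Let $\overline Y=\overline S\times\mathbb P^r\subset\mathbb P^\mu\times\mathbb P^r$. For an irreducible curve $C\subset\overline Y$, let $\deg_1C$ and $\deg_2C$ be its degrees with respect to the two factors. Let $m_{y,T}(C)$ be the sum of the orders of $J_{y,T}$ at the points above $y$ of the normalization of $C$.

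**Lemma 7.** *Let $y=(x,v_0)$ be free, let $E\ge1$ be an integer, and put $k_0=(8E)^\mu$. For all large $T$, every irreducible curve $C\subset\overline Y$ satisfies*
$$m_{y,T}(C)\le (T/E)\deg_1C+k_0\deg_2C. \tag{2}$$

*Proof.* Suppose that for infinitely many $T$ some curve $C=C_T$ violates (2). Then $y\in C$. In this proof "bounded" means bounded independently of $T$.

If $C$ lies in the fibre over $x$, then $m_{y,T}(C)=\operatorname{mult}_yC\le\deg_2C$, and (2) holds. So the closure in $S$ of the projection of $C\cap Y$ is a curve $X=X_T$ through $x$.

Let $e\ge1$ be minimal with the following property: for some $\delta$ and infinitely many of these $T$, the curve $X_T$ lies in an irreducible subvariety $Z=Z_T\subset S$ of dimension $e$ and degree at most $\delta$. Keep only such $T$. By minimality and Bézout's theorem, we get a contradiction once we prove, for large $T$:

$(*)$ *Some nonzero element of $\mathcal O(Z)$ of bounded degree vanishes on $X$.*

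*Step 1: vector fields.* At any smooth point of $Z$ there are $\mu-e$ polynomials of degree at most $\delta$ that vanish on $Z$ and have independent differentials. They are obtained from generic projections to $\mathbb A^{e+1}$.

A suitable Jacobian minor of these polynomials is nonzero on $Z$ and vanishes on $\operatorname{Sing}Z$. So $(*)$ holds if $X\subset\operatorname{Sing}Z$.

Otherwise, choose the smooth point on $X$. Cramer's rule gives derivations $\xi_1,\dots,\xi_e$ of $\mathcal O(Z)$, of bounded degree, that form a frame of the tangent bundle of $Z$ at all but finitely many points of $X$. Extend them to $\mathcal O(Z)[v]$ by
$$\xi(v)=\sum_{i\le d}\xi(x_i)G_iv.$$
They commute with substitution of solutions of (1). They do not raise the degree in $v$, and they raise the degree in $x$ by at most a bounded number $c_0\ge1$.

*Step 2: an auxiliary polynomial.* On each branch of $Z$ at $x$, the linear forms $\ell$ for which $\ell(v_y)$ is algebraic over $\mathbb C(Z)$ form a proper subspace. Choose $\ell$ outside these finitely many subspaces.

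Let $H(D)$ be the dimension of the space of elements of $\mathcal O(Z)$ of degree at most $D$. For an integer $a\ge1$ we have $H(aD)\le a^\mu H(D)$. Indeed, the standard monomials for a graded monomial order are closed under taking divisors, and the map $\alpha\mapsto\lfloor\alpha/a\rfloor$ on exponents is at most $a^\mu$ to one.

Take $D=\lceil T/(4E)\rceil$. Then
$$\dim\mathcal O_{Z,x}/\mathfrak m_x^{2T}\le H(2T)\le k_0H(D).$$
Hence there are $g_0,\dots,g_{k_0}\in\mathcal O(Z)$ of degree at most $D$, not all zero, such that $P=\sum g_i\ell(v)^i$ satisfies $P_y\in\mathfrak m_x^{2T}$ on $Z$. By the choice of $\ell$, the germ $P_y$ is nonzero on every branch of $Z$ at $x$.

*Step 3: vanishing along $C$.* Put $\varepsilon=1/(2Ec_0)$, and let $\Xi$ be a word of length at most $\varepsilon T$ in the $\xi_i$. For $T\ge4E$, the polynomial $\Xi P$ has bidegree at most $(T/E,k_0)$, and $(\Xi P)_y\in\mathfrak m_x^T$. Thus $\Xi P$ lies in the image of $J_{y,T}$ in $\mathcal O(Z)[v]$. Since (2) fails, $\Xi P$ vanishes identically on $C$.

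It follows that, for all but finitely many $y'=(x',v')\in C\cap Y$, the germ $P_{y'}$ on $Z$ vanishes to order at least $\varepsilon T$ at $x'$.

This germ is nonzero when $y'$ is close enough to $y$. To see this, take a neighbourhood $\Omega$ of $x$ on which (1) has a fundamental matrix. Suppose the germs vanish along a sequence $y'\to y$. Along a subsequence, $P_{y'}$ then vanishes on one fixed irreducible component of $Z\cap\Omega$ through $x$. In the limit so does $P_y$, contrary to Step 2.

*Step 4: a Wronskian.* Put $\rho_0=\dim\mathbb C[v]_{\le k_0}$. The $\mathbb C(Z)$-span of all the $\Xi P$, for words of any length, has dimension $\rho\le\rho_0$. It has a basis $\Xi_1P,\dots,\Xi_\rho P$ given by words of length less than $\rho_0$. Let $W\in\mathcal O(Z)$ be a nonzero $\rho\times\rho$ minor of the matrix of their coefficients with respect to the monomials in $v$. For large $T$ we have $\deg W\le\rho_0T$.

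Take $y'$ as in Step 3, with $P_{y'}\ne0$. Near $x'$ write $v=\Phi w$, where $\Phi$ is a fundamental matrix. The derivations kill $w$. Write
$$P=\sum_{i=1}^{\rho'}\varphi_i\,p_i(w),$$
where the holomorphic germs $\varphi_i$ on $Z$ are linearly independent over $\mathbb C$, and so are the polynomials $p_i\in\mathbb C[w]$.

Linearly independent germs have linearly independent Taylor series, so $\rho'=\rho$. Since $P_{y'}$ is a nonzero linear combination of the $\varphi_i$, we may assume $\varphi_1=P_{y'}$. Now $W$ is $\det(\Xi_j\varphi_i)$ times a holomorphic function. Hence, for large $T$,
$$\operatorname{ord}_{x'}W\ge\varepsilon T-\rho_0\ge\varepsilon T/2$$
at infinitely many points $x'\in X$.

*Step 5: lowering the degree.* Let $p:Z\to\mathbb A^e$ be a generic linear projection. It is finite, and étale at almost all points of $X$. The norm of $W$ is a nonzero polynomial of degree at most $\delta\rho_0T$, with multiplicity at least $\varepsilon T/2$ along the curve $p(X)$. For $e=1$ this is absurd.

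For $e>1$, let $I$ be the homogeneous ideal of the closure of $p(X)$ in $\mathbb P^e$. The theorem of Ein–Lazarsfeld–Smith [ELS] states that the symbolic powers of a radical ideal of codimension at most $e$ on a smooth variety satisfy $I^{(eq)}\subset I^q$. Take $q=\lfloor\varepsilon T/(2e)\rfloor$. The homogenized norm lies in $I^q$, so $I$ contains a nonzero form of degree at most $\delta\rho_0T/q$. This degree is bounded. Pulling the form back to $Z$ proves $(*)$. ∎

*Proof of Theorem 6.* Let $\pi$ be the blow-up of $\overline Y$ along the ideal sheaf $J=\bigcap_yJ_{y,T}$. Let $\mathcal E$ be its exceptional divisor, and put $L=\mathcal O(T,k)$.

Summing (2) over $y\in\Sigma$ shows that $\pi^*L-\mathcal E$ has nonnegative degree on every curve not contracted by $\pi$. It has positive degree on contracted curves. So it is nef. Since $a\pi^*L-\mathcal E$ is ample for large $a$, convexity shows that $2\pi^*L-\mathcal E$ is ample.

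For large $n$ we have $\pi_*\mathcal O(-n\mathcal E)=J^n$, and the higher direct images vanish [Lz, Lemma 5.4.24]. Serre vanishing therefore gives $H^1(\overline Y,J^n\otimes L^{2n})=0$ for large $n$. Finally, for large $n$, every section of $L^{2n}$ on $\overline Y$ comes from $\mathbb P^\mu\times\mathbb P^r$. ∎

## 3. Leaves carry few points of small height

Now let $S$ and (1) be defined over a number field $K\subset\mathbb C$. Assume that (1) is a direct summand of a sum of copies of $\operatorname{End}H^1_{dR}(\mathcal A/S)$, with its Gauss–Manin connection, for an abelian scheme $\mathcal A/S$. All constants in this section depend only on these data. We write $\|x\|=\max(1,|x_1|,\dots,|x_\mu|)$, and $\operatorname{ht}$ for the absolute logarithmic Weil height.

For $y=(x,v_0)$, expand
$$x_j(t)=\sum_sx_{j,s}(x)t^s,\qquad v_y(t)=\sum_s\Phi_s(x)v_0\,t^s .$$
Here $x_{j,s}\in\mathcal O(S)$ and $\Phi_s\in M_r(\mathcal O(S))$. The next lemma is the usual G-function property.

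**Lemma 8.** *There are constants $c$ and $C_p\ge1$ for $p\le\infty$, with $C_p=1$ for almost all $p$, such that the following holds. For every absolute value on $\overline{\mathbb Q}$ extending $|\cdot|_p$, every $x\in S(\overline{\mathbb Q})$ and every $s\neq0$,*
$$|x_{j,s}(x)|\le(C_p\|x\|^c)^{|s|},\qquad|\Phi_s(x)|\le(C_p\|x\|^c)^{|s|}\,p^{c\lfloor\log_p|s|\rfloor}.$$
*The last factor is omitted when $p=\infty$.*

*Proof.* Repeated differentiation shows that $x_{j,s}$ and $\Phi_s$ have degree $O(|s|)$. It also gives the bounds at any fixed place, with $c$ independent of the place.

For almost all $p$, all the data have good reduction and $(x_1,\dots,x_d)$ remains étale. Then the $x_{j,s}$ are integral on the model of $S$. Moreover $H^1_{dR}$ is an $F$-crystal, so the solutions of (1) at integral points over unramified extensions converge on the open unit polydisc [Ka, Proposition 3.1].

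The Dwork–Robba theorem [DGS, IV.3] applies to a system of rank $r$ in one variable, with integral coefficients, that is solvable on the open unit disc. It bounds the coefficient of degree $i$ of the normalized fundamental matrix by $p^{(r-1)\lfloor\log_pi\rfloor}$. Apply it on all lines through such a point. Since the special fibre is reduced, we find that $p^{(r-1)\lfloor\log_p|s|\rfloor}\Phi_s$ is integral on the model.

For almost all $p$, a fixed monic Gröbner basis of the ideal of $S$, for a graded order, is integral. An integral function of degree at most $D$ is then represented by an integral polynomial of degree at most $D$. This gives the bounds at every $x$, with $C_p=1$. ∎

Let $\mathbb D\subset\mathbb C^d$ be the closed unit polydisc, and fix $x_*\in S(\mathbb C)$.

**Lemma 9.** *For each $h\ge2$ there is a family $\mathcal U_h$ of $O(h^d)$ injective holomorphic maps $\psi$, from neighbourhoods of $\mathbb D$ to $S(\mathbb C)$, such that:*

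1. *the sets $\psi(\frac14\mathbb D)$ cover $\{x:\log\|x\|\le h\}$;*
2. *on $\mathbb D$, both $\log\|\psi\|$ and $\log|\det(\partial\psi_i/\partial z_j)_{i,j\le d}|$ are $O(h)$ in absolute value;*
3. *each $\psi(0)$ is joined to $x_*$ by a path of Kobayashi length $O(\log h)$ in $S(\mathbb C)$.*

*Proof.* Take a smooth compactification of $S_{\mathbb C}$ with normal crossings boundary. Cover it by finitely many coordinate polydiscs $\{|\zeta_i|<1\}$, in each of which $S=\{\zeta_1\cdots\zeta_a\ne0\}$, so that the half-size polydiscs still cover.

On $\{|\zeta_i|\le3/4\}$, the function $1+\log\|x\|$ is comparable to $1+\sum_{i\le a}\log|\zeta_i|^{-1}$. This follows from Łojasiewicz's inequality, because the $x_j$ are meromorphic and $\|x\|\to\infty$ at the boundary. The Jacobian of $(x_1,\dots,x_d)$ is a unit times a Laurent monomial in $\zeta_1,\dots,\zeta_a$.

For $i\le a$, cover the annulus $e^{-Ch}\le|\zeta_i|\le1/2$ by the quarter-size discs of $O(h)$ discs $|\zeta_i-b|\le|b|/2$ centred in it. For $i>a$, use $O(1)$ discs of radius $1/4$ in the same way. Products of these discs satisfy properties 1 and 2.

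Property 3 holds because the annulus has diameter $O(\log h)$ in the Poincaré metric of the punctured unit disc. ∎

An *$h$-plaque* is a set $\{(\psi(z),v(z)):z\in\frac14\mathbb D\}$, where $\psi\in\mathcal U_h$ and $v$ is a solution of (1) along $\psi$.

**Theorem 10.** *Let $h\ge2$. Let $\Sigma\subset Y(\overline{\mathbb Q})$ be a nonempty $\mathrm{Gal}(\overline{\mathbb Q}/K)$-stable set of free points. Suppose that $|\Sigma|\le e^h$, and that $\operatorname{ht}(x)\le h$ for all $(x,v_0)\in\Sigma$. If at least half of the points of $\Sigma$ lie on a union of $Q$ $h$-plaques, then*
$$|\Sigma|\ll Q\,h^d .$$

No bound is assumed on the heights of the vectors $v_0$.

*Proof.* Put $E=|\Sigma|$ and $k=E(8E)^\mu$, so that $\log k\ll h$. Choose $T$ so large that Theorem 6 applies and

* $T\ge k^2$;
* $T\ge k\operatorname{ht}(v_0)$ for all $(x,v_0)\in\Sigma$;
* $(1+\sup_{\mathbb D}|v|)^{2k}\le e^T$ for the solutions $v$ defining the $Q$ plaques.

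Then choose $n$ large. A basis of $\mathcal O(Y)/J_{y,T}^n$ is given by the monomials $t^su^\beta$ with $(s,\beta)$ in
$$I=\{(s,\beta)\in\mathbb N^d\times\mathbb N^r:\lfloor|s|/T\rfloor+|\beta|<n\}.$$
Put $R=E|I|$, so that $R\gg E(nT)^dn^r$.

Form the matrix whose rows are indexed by $(y,s,\beta)\in\Sigma\times I$ and whose columns are indexed by the monomials $P$ of bidegree at most $(2nT,2nk)$. Its entry is the coefficient of $t^su^\beta$ in $P(x(t),v_y(t)+u)$. By Theorem 6 it has a nonzero $R\times R$ minor $\Delta$. The Galois group permutes the rows, so $\Delta^2\in K$.

*Lower bound.* Replace $v_y$ by its Taylor polynomial of degree less than $T$. This changes $u$ by an element of $(t)^T$. The substitution acts unipotently on $\mathcal O(Y)/J_{y,T}^n$, so $\Delta$ does not change.

By Lemma 8, at a place above $p<\infty$ each entry in a row belonging to $(x,v_0)$ is now at most
$$C_p^{nT}\,\|x\|^{(c+2)nT}\,\|v_0\|^{2nk}\,p^{c\,e_p}. \tag{3}$$
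Here $e_p$ is the maximum of $\sum_i\lfloor\log_ps_i\rfloor$ over families of at most $2nk$ integers $1\le s_i<T$ with $\sum s_i\le nT$. At archimedean places, Cauchy's inequality gives (3) without the last factor, after enlarging $C_\infty$.

We estimate $e_p$ in three ranges.

* For $p\ge T$ we have $e_p=0$.
* For $p\le T/k$ we have $e_p\log p\le2nk\log T$. There are $O(T/(k\log T))$ such primes, since $T/k\ge\sqrt T$.
* For $T/k<p<T$ we have $p^2>T$, so $e_p\le nT/p$.

Hence, by Mertens' estimate,
$$\sum_pe_p\log p\ll nT+nT\sum_{T/k<p<T}\frac{\log p}p\ll nT(1+\log k)\ll nTh.$$

Expand $\Delta$, and apply the product formula to $\Delta^2$. Since $\Sigma$ is Galois-stable, the terms $\log\|x\|$ and $\log\|v_0\|$ add up to heights. The archimedean factor $R!$ is harmless, because $\log R\ll nTh$. At the given complex place we obtain
$$\log|\Delta|\ge-C\,R\,nTh. \tag{4}$$

*Upper bound.* Call a point of $\Sigma$, and its rows, *good* if it lies on one of the $Q$ plaques. Assign one such plaque $\Pi=(\psi,v)$ to each good point $y$, and let $z_y\in\frac14\mathbb D$ be its parameter.

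For a good point, use the untruncated solution and replace the coordinates $t$ by $z-z_y$. This is a linear change of the block of rows belonging to $y$. It is block triangular with respect to $|s|$, and its diagonal blocks are symmetric powers of the Jacobian matrix. By Lemma 9, these changes together alter $\log|\Delta|$ by $O(R\,nTh)$.

Define row vectors $F_{\Pi,\beta,a}$ by
$$P(\psi(z),v(z)+u)=\sum_{a,\beta}F_{\Pi,\beta,a}(P)\,z^au^\beta .$$
By Cauchy's inequality their entries are at most $e^{CnTh}$. The new row $(y,s,\beta)$ is
$$\sum_a\binom as z_y^{a-s}F_{\Pi,\beta,a},\qquad\text{where}\quad\Big|\binom asz_y^{a-s}\Big|\le4^{|s|}2^{-|a|}.$$

Expand the determinant multilinearly in the good rows, of which there are at least $R/2$. A term vanishes unless its triples $(\Pi,\beta,a)$ are pairwise distinct. Put
$$A=\Big\lfloor\big(R/(4Qn^r)\big)^{1/d}\Big\rfloor .$$
At most $Qn^rA^d\le R/4$ triples have $|a|<A$. So every nonzero term has $\sum|a|\ge AR/4$. The sum of $\prod2^{-|a|}$ over these terms is at most
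$$2^{-AR/8}\Big(\sum_{a\in\mathbb N^d}2^{-|a|/2}\Big)^R.$$

Bound the remaining rows by (3), using $\sum_{\Sigma}\log\|x\|\le[K:\mathbb Q]Eh$. We obtain
$$\log|\Delta|\le-\tfrac{\log2}8AR+C\,R\,nTh .$$
Comparison with (4) gives $A\ll nTh$. But $A+1\gg nT(E/Q)^{1/d}$. Hence $E/Q\ll h^d$. ∎

## 4. Proof of the main theorem

### 4.1. Two reductions

First, we may assume that $h^{1,-1}(V_\rho)=1$ for every $\rho$. Take abelian varieties $A,A'$ with CM by $F(i)$, whose CM types differ exactly above those $\rho$ where $h^{1,-1}(V_\rho)=0$. Add the motive $\operatorname{Hom}_{F(i)}(h^1(A),h^1(A'))$ to $M$, polarized by a suitable $F$-multiple of the norm form. This does not change $U$.

Next, let $V'$ be the smallest $F$-stable sub-Hodge structure with $B\subset V'_{\mathbb C}$. We must show that $U=V'$. By (D), the orthogonal complement $V''$ of $V'$ underlies a submotive $M''$. Replacing $B$ by $B\oplus M''_{dR}$ replaces $U$ by $U\oplus V''$ and $V'$ by $V$. So we may assume:

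**(G)** *No proper $F$-stable sub-Hodge structure of $V$ contains $B$ in its complexification.*

We suppose that $U\ne V$ and derive a contradiction. Put $f=[F:\mathbb Q]$, $\nu=\dim_FV$ and $g=\nu f$. Fix an integer $N$ with
$$fN>4g^3+g\nu. \tag{5}$$
Constants may now depend on all these data. They do not depend on the integer $m$ below, which will tend to infinity.

### 4.2. A large quadratic space

Choose an $F$-basis $e_1,\dots,e_\nu$ of $V$ and a $\mathbb Q$-basis $\theta_1,\dots,\theta_f$ of $F$. Put $\kappa=\sum\theta_a^2$. On $\Lambda=V\oplus F^N$ define
$$q_\Lambda(v,w)=q(v)-\epsilon\kappa\sum_iv_i^2+\epsilon\sum_jw_j^2 .$$
Take $\epsilon>0$ rational and so small that $q_\Lambda$ has signature $(N+\nu-2,2)$ at every real place.

Let $\mathcal X_m$ be the set of integer $N\times g$ matrices $X$ with $X^{\mathsf T}X=m^2I_g$. Label their columns $X_{i,a}$, for $i\le\nu$ and $a\le f$. For $X\in\mathcal X_m$, the formula
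$$\iota_X(e_i)=\Big(e_i,\ \frac1m\sum_a\theta_aX_{i,a}\Big)$$
defines an $F$-linear isometric embedding $V\to\Lambda$. It determines $X$.

The orthogonal complement of $\iota_X(V)$ is totally positive definite. Giving it type $(0,0)$ extends the Hodge structure of $V$ to a Hodge structure $z_X$ on $\Lambda$.

The $F$-linear Hodge structures of K3 type on $\Lambda$ polarized by $q_\Lambda$ form a finite union of Hermitian symmetric domains. The construction of $z_X$ extends continuously to all points $X/m$ of the real Stiefel manifold, which is compact and connected. So all the $z_X$, for all $m$, lie in a fixed compact subset of one of these domains, which we call $\mathcal D$.

**Lemma 11.** $|\mathcal X_m|\gg m^{g(N-4g^2)}$.

*Proof.* Choose the first $N-4g^2$ rows freely, with integer entries of absolute value at most $m/\sqrt{gN}$. Call the resulting matrix $X'$. Then $G=m^2I-X'^{\mathsf T}X'$ is diagonally dominant. Its quadratic form is
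$$\sum_{i<j}|G_{ij}|(x_i\pm x_j)^2+\sum_i\Big(G_{ii}-\sum_{j\ne i}|G_{ij}|\Big)x_i^2 .$$
There are at most $g^2$ terms, and each coefficient is a sum of four squares. So the form is a sum of $4g^2$ squares of integral linear forms. These supply the remaining rows. ∎

### 4.3. The Shimura variety

We recall the Kuga–Satake construction [De3], performed over $F$. Let $H$ be the Clifford algebra of $\Lambda$ over $F$, viewed as a $\mathbb Q$-vector space.

For $z\in\mathcal D$, let $J_z\in H\otimes\mathbb R$ be, at each real place, the product of an oriented orthonormal basis of the negative plane defined by $z$. Left multiplication by $J_z$ is a complex structure on $H\otimes\mathbb R$. These complex structures are polarized by a single rational symplectic form. They belong to a Shimura datum of Hodge type, whose group consists of the elements of $\operatorname{Res}_{F/\mathbb Q}\mathrm{GSpin}(\Lambda)$ with spinor norm in $\mathbb G_{m,\mathbb Q}$.

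Fix a self-dual lattice $H_{\mathbb Z}$ and a sufficiently small neat level preserving it. We obtain a smooth connected quasi-projective variety $S_0=\Gamma\backslash\mathcal D$ and a principally polarized abelian scheme $\mathcal A/S_0$, with fibres $(H\otimes\mathbb R,J_z)/H_{\mathbb Z}$. Both are defined over $\overline{\mathbb Q}$, and the classifying map of $\mathcal A$ has finite fibres [De2].

Left multiplication embeds $\Lambda$ in $\operatorname{End}H$. This defines a sub-variation of Hodge structure $\mathbb L\subset\operatorname{End}H_1(\mathcal A/S_0)$ whose fibre at $z$ is $(\Lambda,z)$. Put $\Lambda_{\mathbb Z}=\Lambda\cap\operatorname{End}H_{\mathbb Z}$, and let $\mathbb L_{\mathbb Z}$ be the corresponding lattice in $\mathbb L$.

A projector onto $\mathbb L$, the action of $F$, and the form $\operatorname{Tr}_{F/\mathbb Q}q_\Lambda$ are flat Hodge tensors. They are algebraic, by regularity of the Gauss–Manin connection. They are defined over $\overline{\mathbb Q}$, because by (D) their values at one algebraic point are. So the flat bundle $\mathcal L$ attached to $\mathbb L$ is defined over $\overline{\mathbb Q}$.

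Let $b_1,\dots,b_l$ be a basis of $B$. Cover $S_0$ by finitely many affine open sets $S$ that have étale coordinates and trivialize $\mathcal L$. Choose a number field $K$ over which all these objects are defined, including $M$, its $F$-action, its polarization and the $b_i$. On each $S$, the connection $\mathcal L^{\oplus l}$ satisfies the hypotheses of Section 3.

Choose a lattice $V_{\mathbb Z}\subset V$ whose profinite completion is Galois-stable; the lattice cut out by integral cohomology will do. After multiplying it by a fixed integer, we have $m\,\iota_X(V_{\mathbb Z})\subset\Lambda_{\mathbb Z}$ for all $m$ and all $X\in\mathcal X_m$.

### 4.4. Marked points

A *marked point of level $m$* is a pair $(x,\iota)$, where $x\in S_0(\mathbb C)$ and $\iota:V\to\mathbb L_x$ is an $F$-linear isometric morphism of Hodge structures with $m\,\iota(V_{\mathbb Z})\subset\mathbb L_{\mathbb Z,x}$. It defines a point
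$$y(x,\iota)=(x,\iota(b_1),\dots,\iota(b_l))$$
in the total space of $\mathcal L^{\oplus l}$. Let $\mathcal Y_m$ be the set of all these points. Each $X\in\mathcal X_m$ gives a marked point $(x_X,\iota_X)$, and hence a point $y_X\in\mathcal Y_m$.

Both $V^{1,-1}$ and $\mathbb L_x^{1,-1}$ have dimension $f$. Therefore
$$\mathbb L_x^{1,-1}=\iota(V^{1,-1}). \tag{6}$$
So if $x$ is lifted to $z\in\mathcal D$, the resulting rational linear map $\iota:V\to\Lambda$ determines $z$.

**Lemma 12.** *The set $\mathcal Y_m$ consists of algebraic points and is stable under $\mathrm{Gal}(\overline{\mathbb Q}/K)$.*

*Proof.* Let $\sigma\in\mathrm{Aut}(\mathbb C/K)$. By (D), the morphism $\iota:V\to\operatorname{End}H_1(\mathcal A_x)$ has a conjugate $\iota^\sigma:V\to\operatorname{End}H_1(\mathcal A_{\sigma x})$, which is again a morphism of Hodge structures.

The de Rham realization shows that $\iota^\sigma$ is an $F$-linear isometry into $\mathbb L_{\sigma x}$, and that $\iota^\sigma(b_i)=\sigma(\iota(b_i))$. The étale realization shows that $m\,\iota^\sigma(V_{\mathbb Z})$ is integral. Thus $\sigma y(x,\iota)=y(\sigma x,\iota^\sigma)\in\mathcal Y_m$.

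By (6), $\mathcal Y_m$ is countable. A point with countable orbit under $\mathrm{Aut}(\mathbb C/K)$ is algebraic. ∎

**Lemma 13.** *Every point of $\mathcal Y_m$ lying over $S$ is free.*

*Proof.* Suppose that the flat section through $y(x,\iota)$ is algebraic on a branch of a subvariety $Z\ni x$ of positive dimension. Pull it back to a resolution of $Z$, near a point above $x$ on that branch. It has finitely many analytic continuations. So it becomes monodromy-invariant on a connected finite étale cover $\widetilde Z$ of the resolution.

By the theorem of the fixed part [De1, 4.1.2], the monodromy invariants of $\mathbb L$ on $\widetilde Z$ form a constant sub-variation of Hodge structure. It is $F$-stable, and its complexified fibre at the chosen point contains $\iota(B)$. By (G), this fibre contains $\iota(V)$. By (6), the constant sub-variation contains all of $\mathbb L^{1,-1}$. So the period map is constant on $\widetilde Z$, which contradicts $\dim Z>0$. ∎

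**Lemma 14.** *The map $X\mapsto y_X$ has fibres of bounded size. If $m\ge2$ and $x_X\in S$, then $\operatorname{ht}(x_X)\ll\log m$.*

*Proof.* If $y_X=y_{X'}$, then some $\gamma\in\Gamma$ satisfies $\gamma z_X=z_{X'}$ and $\gamma\iota_X(b_i)=\iota_{X'}(b_i)$ for all $i$. The $F$-linear morphism of Hodge structures $\gamma\iota_X-\iota_{X'}$ kills $B$, so it vanishes by (G). Only boundedly many $\gamma$ occur, because the $z_X$ lie in a fixed compact set. This proves the first claim.

Fix $X_0\in\mathcal X_1$. Move its columns to those of $X/m$ one at a time, each time reflecting in the difference of the two vectors if they differ. This gives $O\in \mathrm O_N(\mathbb Q)$ with $OX_0=X/m$. It is a product of at most $g$ reflections in integer vectors of size $m^{O(1)}$. Then $z_X=(1\oplus O)z_{X_0}$.

The product $w$ of these vectors in the Clifford algebra satisfies $wJ_{z_{X_0}}=J_{z_X}w$. So left multiplication by a bounded integer multiple of $w$ is an isogeny $\mathcal A_{x_{X_0}}\to\mathcal A_{x_X}$ of degree $m^{O(1)}$.

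We use two results of Faltings [Fa, §§3–4]. An isogeny $\varphi$ changes the stable Faltings height $h_F$ by at most $\frac12\log\deg\varphi$. A Weil height on the moduli space of principally polarized abelian varieties is $O(\max(1,h_F))$. Hence the moduli point of $\mathcal A_{x_X}$ has height $O(\log m)$. The classifying map has finite fibres, so the same holds for $x_X$. ∎

### 4.5. The contradiction

By Lemmas 11 and 14, for each $m$ there is a chart $S$ over which lie $\gg m^{g(N-4g^2)}$ distinct points $y_X$. Let $\Sigma$ be the union of their Galois orbits over $K$. By Lemmas 12–14, $\Sigma$ is a finite Galois-stable subset of $\mathcal Y_m$ consisting of free points, and
$$|\Sigma|\gg m^{g(N-4g^2)},\qquad\operatorname{ht}(x)\ll\log m\quad\text{for }(x,v_0)\in\Sigma. \tag{7}$$

The average of $\log\|x\|$ over $\Sigma$, at the given complex place, is $O(\log m)$. Take $h=C_1\log m$ with $C_1$ large. Then at least half of the points of $\Sigma$ satisfy $\log\|x\|\le h$. They therefore lie over the sets $\psi(\frac14\mathbb D)$, $\psi\in\mathcal U_h$. We now count these points and their plaques.

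Fix a lift $z_*\in\mathcal D$ of $x_*$. Lift each $\psi$ to $\mathcal D$ along the path in Lemma 9. By the Schwarz lemma, the lift of $\psi(\frac14\mathbb D)$ lies within distance $O(\log h)$ of $z_*$. So on this set the Hodge norms on $\Lambda$ differ from the one at $z_*$ by a factor at most $h^{O(1)}$.

For a marked point over $\psi(\frac14\mathbb D)$, the lift turns $\iota$ into an $F$-linear map $V\to\Lambda$. This map preserves Hodge norms, being an isometric morphism of Hodge structures. So for fixed $v\in V_{\mathbb Z}$, the vector $m\,\iota(v)\in\Lambda_{\mathbb Z}$ has norm at most $mh^{O(1)}$ at $z_*$. The lattice $\Lambda_{\mathbb Z}$ has rank $f(N+\nu)$. Thus the number of possibilities for $\iota(v)$ is at most
$$h^{O(1)}m^{f(N+\nu)}. \tag{8}$$

Apply (8) to an $F$-basis of $V$ contained in $V_{\mathbb Z}$. Since $\psi$ and $\iota$ determine $y(x,\iota)$, we get $|\Sigma|\le m^{O(1)}$. After increasing $C_1$, we may therefore assume that $|\Sigma|\le e^h$.

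Now apply (8) to an $F$-basis of $U$ contained in $V_{\mathbb Z}$. It has at most $\nu-1$ elements. Flat sections are constant in Betti coordinates, so the plaque over $\psi$ through $y(x,\iota)$ is determined by the vectors $\iota(b_i)\in\Lambda_{\mathbb C}$. Since $b_i\in U_{\mathbb C}$, these vectors are determined by $\iota|_U$. Hence at least half of $\Sigma$ lies on
$$Q\le h^{O(1)}m^{(g-f)(N+\nu)}$$
plaques.

Theorem 10 and (7) give
$$m^{g(N-4g^2)}\ll(\log m)^{O(1)}\,m^{(g-f)(N+\nu)} .$$
The exponent on the left exceeds the one on the right by $fN-4g^3-(g-f)\nu$, which is positive by (5). This is impossible for large $m$. Hence $U=V$, and Theorem 5 is proved. ∎

## 5. Proofs of the applications

**Proof of Theorem 1.** Write $H^2(X,\mathbb Q(1))=\mathrm{NS}(X)_{\mathbb Q}\oplus T$. The transcendental part $T$ is an irreducible Hodge structure with $h^{1,-1}=1$. It underlies a $\mathbb Q$-motive of K3 type.

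The linear form $\lambda=\frac1{2\pi i}\int_\gamma$ is rational on $H^2(X,\mathbb Q(1))$. By hypothesis $\lambda|_T\ne0$, and the component $\omega_T$ of $\omega$ in $T_{dR}$ is nonzero. The other component contributes an algebraic number to $\lambda(\omega)$.

Suppose that $\beta=\lambda(\omega_T)$ is algebraic. Apply Theorem 5 to $T\oplus\mathbb Q(0)$ and the line $B$ spanned by $(\omega_T,\beta)$. The sub-Hodge structure $U$ lies in the graph of $\lambda|_T$, and it projects nontrivially to $T$. Since $T$ is irreducible and not isomorphic to $\mathbb Q(0)$, it follows that $U\supset T\oplus0$. So $\lambda|_T=0$, a contradiction. ∎

**Proof of Corollary 2.** On $X=E\times E'$, let $\gamma$ be the product of the two given cycles. It is nonzero, has self-intersection zero, and is orthogonal to the ample class $[E\times0]+[0\times E']$. By the Hodge index theorem it is not algebraic.

Apply Theorem 1 to classes in $H^1_{dR}(E)\otimes H^1_{dR}(E')$. A nonzero holomorphic 2-form is never a combination of divisor classes, which gives part 1. If the curves are not isogenous, no nonzero class in this space is such a combination, which gives part 2. If $E'=E$ has no CM, only the alternating tensors are. Taking symmetric tensors, and the same cycle twice, gives part 3. ∎

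**Proof of Corollary 3.** Choose $\omega$ so that the lattice $\omega(\mathbb Z+\mathbb Z\tau)$ has algebraic invariants $g_2,g_3$. Since $j'(\tau)\ne0$, we have $g_2g_3\neq0$. The classical formula
$$j'(\tau)=18\,\frac{g_3}{g_2}\,j(\tau)\,\frac{\omega^2}{2\pi i}$$
and part 1 of Corollary 2 finish the proof. ∎

**Proof of Theorem 4.** Put $\tau'=g\tau=(a\tau+b)/(c\tau+d)$, and let $E,E'$ be elliptic curves over $\overline{\mathbb Q}$ with invariants $j(\tau),j(\tau')$. Write
$$W=H^1(E)\otimes H^1(E')(1)=W_0\oplus T,$$
where $W_0$ is the space of Hodge classes. Since $E$ has no CM, $\dim W_0\le1$.

The representation $T_{\mathbb R}$ of the Hodge group is irreducible. Indeed, if the curves are isogenous, it is the symmetric square of the standard representation of $\mathrm{SL}_2$. Otherwise the Hodge group of $E\times E'$ is the product of the two Hodge groups. Then $T_{\mathbb R}$ is the exterior tensor product of an absolutely irreducible representation and an irreducible one.

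Apply Theorem 5 to $W\otimes F$. Its de Rham realization is $\bigoplus_{\rho:F\to\mathbb R}W_{dR}$. Let $B$ be the line of holomorphic 2-forms in the summand of the given embedding. Then $U$ is a nonzero $F$-stable sub-Hodge structure of $T\otimes F$. By irreducibility, $U=T\otimes F$.

The periods of the holomorphic 2-form are proportional to $(1,\tau,\tau',\tau\tau')$. So the relation $c\tau\tau'+d\tau'-a\tau-b=0$ gives a nonzero $F$-linear form on $W\otimes F$ that kills $B$, and hence kills $U=T\otimes F$. The space of such forms has dimension at most one and is defined over $\mathbb Q$. Therefore $(a,b,c,d)$ is proportional to a rational vector. ∎

## References

[An1] Y. André, *G-functions and Geometry*, Vieweg, 1989.

[An2] Y. André, On the Shafarevich and Tate conjectures for hyperkähler varieties, *Math. Ann.* 305 (1996).

[BBU] G. Baldi, G. Binyamini, D. Urbanik, Algebraic Hodge generic points are dense, arXiv:2606.08882.

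[BC] J.-B. Bost, F. Charles, Some remarks concerning the Grothendieck period conjecture, *J. reine angew. Math.* 714 (2016).

[Ch] G. V. Chudnovsky, *Contributions to the Theory of Transcendental Numbers*, AMS, 1984.

[De1] P. Deligne, Théorie de Hodge II, *Publ. Math. IHÉS* 40 (1971).

[De2] P. Deligne, Travaux de Shimura, Séminaire Bourbaki, exp. 389 (1971).

[De3] P. Deligne, La conjecture de Weil pour les surfaces K3, *Invent. Math.* 15 (1972).

[DGS] B. Dwork, G. Gerotto, F. Sullivan, *An Introduction to G-functions*, Princeton, 1994.

[DMOS] P. Deligne, J. Milne, A. Ogus, K. Shih, *Hodge Cycles, Motives, and Shimura Varieties*, Lecture Notes in Math. 900, 1982.

[ELS] L. Ein, R. Lazarsfeld, K. Smith, Uniform bounds and symbolic powers on smooth varieties, *Invent. Math.* 144 (2001).

[Fa] G. Faltings, Endlichkeitssätze für abelsche Varietäten über Zahlkörpern, *Invent. Math.* 73 (1983).

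[FN1] S. Fischler, M. Nakamaye, Connecting interpolation and multiplicity estimates in commutative algebraic groups, arXiv:1209.2354.

[FN2] S. Fischler, M. Nakamaye, Seshadri constants and interpolation on commutative algebraic groups, arXiv:1205.4088.

[HW] A. Huber, G. Wüstholz, *Transcendence and Linear Relations of 1-Periods*, Cambridge, 2022.

[Ka] N. Katz, Travaux de Dwork, Séminaire Bourbaki, exp. 409 (1972).

[KSV] T. Kreutz, M. Shen, C. Vial, De Rham–Betti classes with coefficients, arXiv:2206.08618.

[La] S. Lang, Transcendental numbers and diophantine approximations, *Bull. AMS* 77 (1971).

[Lz] R. Lazarsfeld, *Positivity in Algebraic Geometry I*, Springer, 2004.

[OAI] OpenAI, The irrationality exponent of π is 2, preprint, September 2026, github.com/openai/math.

[Tr] P. Tretkoff, K3 surfaces with algebraic period ratios have complex multiplication, *Int. J. Number Theory* 11 (2015).

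[Wa] M. Waldschmidt, Elliptic functions and transcendence, in *Surveys in Number Theory*, Springer, 2008.

[Wu] G. Wüstholz, Algebraische Punkte auf analytischen Untergruppen algebraischer Gruppen, *Ann. of Math.* 129 (1989).
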